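\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defin}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\newcommand{\SSS}{\mathcal S}
\newcommand{\id}{\mathrm{id}}

\title{\textbf{Universal Dynamics in Quadratic Maps of the Plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $d\ge2$, the polynomial maps of $\R^2$ of degree at most $d$ contain an open set in which the generic map is universal: its iterates, rescaled by affine maps, approximate every diffeomorphism of the plane. Such a map has infinitely many coexisting copies of every connected hyperbolic planar attractor, for instance of the Plykin attractor. Two parameters are enough. The result holds in the family $(x,y)\mapsto(y,x^2+ay+c)$, and in every real-analytic two-parameter unfolding of a critical homoclinic orbit of a repelling focus.
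\end{abstract}

\section{Introduction}
A polynomial map of the plane is determined by finitely many numbers. One may ask whether this limits the attractors which it can have at the same time, either in number or in kind. The number is not limited, by the work of Newhouse and Robinson \cite{N,R}. We show that, already in degree two, the kind is not limited either. A single quadratic map can imitate every diffeomorphism of the plane with arbitrary precision.

A \emph{renormalization} of a map $f$ of $\R^2$ is a map $A^{-1}\circ f^N\circ A$ with $A$ affine. For a family of maps we also allow a change of parameters, see Definition \ref{def:ren}. Our basic object is the \emph{Mira family}
$$M_{a,c}(x,y)=(y,\;x^2+ay+c),$$
see \cite{Mi}. It differs from the H\'enon family in that the square falls on the other variable. We determine all the limits of its renormalizations, see Theorem \ref{th:A}.

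\paragraph{Theorem A.} {\it The $\mathcal C^\infty$ closure of the renormalizations of the Mira family is the closed semigroup generated by the fold $(u,v)\mapsto(u,v^2)$ and the smooth two-parameter families of diffeomorphisms of $\R^2$. In particular, it contains every such family of diffeomorphisms.}
\medskip

Earlier coexistence results for polynomial maps of a fixed degree include the following:
\begin{itemize}
\item[-] infinitely many sinks, which persist along codimension two laminations, see \cite{N,R,BMP},
\item[-] two strange attractors, or a strange attractor together with sinks, in the H\'enon family, see \cite{BP},
\item[-] three period doubling Cantor attractors, or one of them together with infinitely many sinks, along codimension three laminations, see \cite{P}.
\end{itemize}
All these attractors come from return maps close to the one-dimensional quadratic family. Much more is known when arbitrary perturbations are allowed. Colli \cite{C} obtained infinitely many strange attractors. Bonatti and D\'iaz \cite{BD2} and Turaev \cite{T1} introduced \emph{universal} maps, whose renormalized iterates approximate all dynamics. These are locally generic in several spaces of smooth or analytic maps, see \cite{GTS,T2} and the recent work of Mints and Turaev \cite{MT}. Those proofs use more and more independent perturbations as the required precision grows, so they do not apply to a given finite-parameter family. See also \cite{GM} for universality in a family of conservative models from celestial mechanics.

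We call a map universal if its renormalizations accumulate at every composition of diffeomorphisms and folds. A \emph{critical loop} is a homoclinic orbit of a repelling focus which passes through a fold, see Definition \ref{def:loop}. This is a codimension one bifurcation. The following is Theorem \ref{th:B}.

\paragraph{Theorem B.} {\it Let $F_t$ be a real-analytic two-parameter family of maps of $\R^2$ which unfolds a critical loop at $t_0$. Every neighborhood of $t_0$ contains a non-empty open set $U$ such that $F_t$ is universal for a residual set of $t\in U$.}
\medskip

Let $\mathrm{Poly}_d$ be the space of polynomial maps of $\R^2$ of degree at most $d$. Our main application is proved in Section \ref{sec:poly}, together with its consequence for attractors.

\paragraph{Theorem C.} {\it There is a non-empty open set of parameters $(a,c)$ in which $M_{a,c}$ is universal for a residual subset. For every $d\ge 2$ there is a non-empty open subset of $\mathrm{Poly}_d$ in which the universal maps are residual.}

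\paragraph{Theorem D.} {\it Let $\Lambda$ be a connected hyperbolic attractor of a diffeomorphism $g$ of $\R^2$, for example a sink or a Plykin attractor \cite{Pl}. Every universal map $f$ has infinitely many pairwise disjoint attractors such that, on each component, an iterate of $f$ is conjugate to $g|\Lambda$.}
\medskip

The dimension and the degree in Theorem C cannot be lowered. The H\'enon family cannot replace the Mira family, because its renormalizations have constant Jacobian. We make no claim on the Lebesgue measure of the set of universal maps.

The difficulty is that two parameters can solve only two equations, while a long composition of prescribed maps imposes many. We store the remaining information in an itinerary. In Section \ref{sec:two} the Mira family produces its period two version. In Section \ref{sec:line} one coordinate follows a long itinerary, which makes the other one undergo a prescribed composition of quadratic polynomials. In Section \ref{sec:comp} this one-dimensional map serves as a counter, which runs through any finite list of planar maps. Section \ref{sec:loop} makes the construction repeatable in every parameter window.

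Several ingredients have known models. The appearance of the Mira family near a focus is the planar form of a rescaling lemma of Gonchenko, Shilnikov and Turaev \cite{GST}. Return maps with two folds are studied in \cite{B1}, and universal semigroups of interval maps in \cite{AST}. Realizing a composition as an iterate through disjoint discs goes back to \cite{T1,T2}. Lemma \ref{lem:lie} is in the spirit of \cite{AL}, and Proposition \ref{prop:blender} uses a blender, see \cite{BD1,B2}.

\section{Preliminaries}
Smooth maps converge if all their derivatives converge uniformly on compact sets. We write $u_n\sim v_n$ if $u_n/v_n\to1$, and $u_n\asymp v_n$ if $|u_n/v_n|$ stays away from $0$ and $\infty$. A \emph{family} is a smooth map $F:\mathcal P\times\R^2\to\R^2$ with $\mathcal P\subset\R^2$ open.

\begin{defin}\label{def:ren}
A renormalization of a family $F$ is a family
$$\R^2\ni p\mapsto A_p^{-1}\circ F^N_{\pi(p)}\circ A_p,$$
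where $N\ge1$, $\pi:\R^2\to\mathcal P$ is smooth and $A_p$ is a smooth family of invertible affine maps. The closure of the set of renormalizations is denoted by $\RR(F)$.
\end{defin}
Since composition is continuous,
\begin{equation}\label{eq:trans}
G\in\RR(F)\ \Longrightarrow\ \RR(G)\subset\RR(F).
\end{equation}

\begin{defin}
Let $\Sigma(u,v)=(u,v^2)$. Let $\SSS$ be the closed semigroup generated by $\Sigma$ and the families $(G_p)_{p\in\R^2}$ of diffeomorphisms of $\R^2$. Let $\SSS_0$ be the closed semigroup of maps generated by $\Sigma$ and the diffeomorphisms. A map is universal if the closure of its renormalizations contains $\SSS_0$.
\end{defin}

\begin{rem}\label{rem:err}
In Sections \ref{sec:two}--\ref{sec:comp} the renormalizations are polynomial in the variables and the parameters. We let these range over bounded subsets of $\mathbb C^4$, so uniform convergence suffices by Cauchy's estimates. The return maps are computed from long recursions, most of whose steps are close to the identity. The increments which we keep have bounded total Lipschitz constant on bounded sets. By the discrete Gronwall inequality, increments whose total size tends to zero can be discarded, as long as the remaining recursion stays bounded.
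\end{rem}

Throughout, $q(x)=x^2-2$, so that $q(2\cos\phi)=2\cos2\phi$. The inverse branches $\pm\sqrt{2+x}$ halve distances in the angle $\phi\in[0,\pi]$.

\begin{lem}\label{lem:cheb}
Let $x_l=2\cos\phi_l$, $\phi_{l+1}=2\phi_l$, be an orbit in $(-2,2)$. Then
$$\prod_{i\le l<j}2x_l=2^{j-i}\,\frac{\sin\phi_j}{\sin\phi_i}.$$
If $|x_l|\ge\rho$ for $i\le l<j$, where $0<\rho\le1$, the product has modulus at least $\rho\,2^{j-i-1}$.
\end{lem}
\begin{proof}
We have $\sin\phi_{l+1}=x_l\sin\phi_l$, which gives the formula. The modulus of the sine decreases only if $|x_l|<1$, and then $|\sin\phi_{l+1}|\ge\rho/2$.
\end{proof}

Along such an orbit, the recursion $\xi_{l+1}=2x_l\xi_l+f_l$ with $\xi_j=0$ has the solution
\begin{equation}\label{eq:back}
\xi_i=-\sum_{i\le l<j}\frac{f_l}{2x_i\cdots2x_l},\qquad \max|\xi_l|\le \frac2\rho\max|f_l|.
\end{equation}
We combine this with the following case of the contraction principle.

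\begin{rem}\label{rem:newton}
Consider an equation $\Xi+\mathcal L\xi+\mathcal B(\xi,\xi)=0$, where $\mathcal L^{-1}$ and the bilinear map $\mathcal B$ have norm at most $C$. If $\|\Xi\|$ is small in terms of $C$, there is a solution $\xi=-\mathcal L^{-1}\Xi+O(\|\Xi\|^2)$.
\end{rem}

We also use Kronecker's theorem in the following form. If $|\alpha|>1>|\beta|>0$, $\alpha\beta<0$ and $\log|\alpha|/\log|\beta|$ is irrational, then every real number is a limit of numbers $\alpha^n\beta^m$ with $n,m\to\infty$.

\section{Return maps with two folds}\label{sec:two}
In this section we gain two further parameters from the choice of an itinerary.

\begin{prop}\label{prop:two}
Let $\kappa\in\R$. For all $(\kappa_1,\kappa_2)$ close enough to $(\kappa,0)$, the family
\begin{equation}\label{eq:two}
(c_1,c_2)\mapsto M_{\kappa_2,c_2}\circ M_{\kappa_1,c_1}
\end{equation}
belongs to $\RR(M)$.
\end{prop}

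Put $\varsigma_0=1$ and $\varsigma_j=-1$ for $j\ge1$. Consider the $\mathcal C^1$ function
$$\Psi(A)=\sum_{j\ge0}\varsigma_j4^{-j}\cos(2^jA).$$
For $A,B>0$ with $\Psi(A)\ne\Psi(B)$ define
\begin{equation}\label{eq:kappa}
H=\frac{A^2-B^2}{2(\Psi(B)-\Psi(A))},\qquad
\kappa_1=H\,\frac{B\Psi'(B)}{A^2},\qquad \kappa_2=H\,\frac{A\Psi'(A)}{B^2}.
\end{equation}
Let $\mathcal D$ be the set of numbers $2\pi i/(3\cdot2^l)$ with $i,l\in\mathbb N$ and $3\nmid i$. It is dense in $(0,\infty)$.

\begin{lem}\label{lem:two}
If $A,B\in\mathcal D$ and $\Psi(A)\ne\Psi(B)$, then the family \eqref{eq:two} with the coefficients \eqref{eq:kappa} belongs to $\RR(M)$.
\end{lem}
\begin{proof}
Orbits of $M_{a,c}$ are the sequences with $u_{i+1}=u_{i-1}^2+au_i+c$. Let $n$ be large and even, and $L=2n+1$. For a sequence of period $2L$ put $x_j=u_{2j}$ and $y_j=u_{L+2j}$. With indices modulo $L$, the recurrence reads
\begin{equation}\label{eq:xy}
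x_{j+1}=x_j^2+c+ay_{j+n+1},\qquad y_{j+1}=y_j^2+c+ax_{j+n+1}.
\end{equation}

\emph{A periodic orbit.} We have $2^nA\equiv\pm2\pi/3$ modulo $2\pi$. Put $A_n=A\mp2^{-n}\pi/6$ and
$$\hat x_1=-2\cos(2^{-n}A_n),\qquad \hat x_j=2\cos(2^{j-n-1}A_n),\quad 2\le j\le L.$$
This is an orbit of $q$ with $\hat x_L=0$, and its other points stay uniformly away from $0$. Define $\hat y_j$ in the same way from $B$.

We look for a solution of \eqref{eq:xy} near $(\hat x,\hat y)$ with $x_0=y_0=0$. The unknowns are the other $x_j,y_j$, together with $a$ and $\epsilon=c+2$. Let $D_j=\prod_{1\le l<j}2\hat x_l$. By \eqref{eq:back}, the linearized system reduces to
$$\hat x_1+2=\sum_{0\le j<L}\frac{\epsilon+a\hat y_{j+n+1}}{D_{j+1}}$$
and the symmetric equation. For fixed $j$ we have $D_{j+1}\to\varsigma_j4^j$ and $\hat y_{j+n+1}\to2\cos(2^jB)$. Up to factors $1+o(1)$ on the left and errors $o(1)$ in the coefficients, the two equations are therefore
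$$4^{-n}A^2=\tfrac23\epsilon+2\Psi(B)a,\qquad 4^{-n}B^2=\tfrac23\epsilon+2\Psi(A)a.$$
So the linearized system has a uniformly bounded inverse in the supremum norm. Remark \ref{rem:newton} gives parameters $(\bar a,\bar c)$ and a periodic orbit $(\bar x,\bar y)$ which is $O(4^{-n})$-close to $(\hat x,\hat y)$. Moreover $4^n\bar a\to H$.

\emph{Scales.} Define $\alpha_j\ne0$ by $\alpha_1=\alpha_0^2$, $\alpha_{j+1}=2\bar x_j\alpha_j$ for $1\le j<L$, and $\alpha_L=\alpha_0$. Define $\beta_j$ likewise from $\bar y$. Then $\alpha_j\sim D_j/D_L^2$ uniformly for $1\le j\le L$. Lemma \ref{lem:cheb} gives
$$D_j=-2^{j-1}\frac{\sin(2^{j-n-1}A_n)}{\sin(2^{-n}A_n)},\qquad j\ge2.$$
Hence $|D_L|\sim8^n/A$ and, for fixed $j\ge0$,
$$\alpha_{j+1}\sim 64^{-n}A^2\varsigma_j4^j,\qquad \alpha_{n+1+j}\sim-16^{-n}A\,2^j\sin(2^jA).$$
Uniformly for $0\le j\le n$, these two numbers are $\asymp64^{-n}4^j$ and $\asymp16^{-n}2^j$. The same holds for $\beta_j$, with $B$ in place of $A$.

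\emph{The return map.} Let $c=\bar c+\Delta c$ and $a=\bar a+\Delta a$, where
$$\tfrac23\Delta c+2\Psi(B)\Delta a=64^{-n}A^2c_1,\qquad \tfrac23\Delta c+2\Psi(A)\Delta a=64^{-n}B^2c_2.$$
Follow an orbit from $(u_0,u_1)=(x_0,y_{n+1})$ for $2L$ steps, and write $x_j=\bar x_j+\alpha_jX_j$, $y_j=\bar y_j+\beta_jY_j$. Then
$$X_{j+1}=X_j+\frac{\alpha_j}{2\bar x_j}X_j^2+\frac{\Delta c+\Delta a\,\bar y_{j+n+1}}{\alpha_{j+1}}+\frac{a\beta_{j+n+1}}{\alpha_{j+1}}Y_{j+n+1},$$
except that for $j=0$ the first two terms are replaced by $X_0^2$. The equation for $Y$ is symmetric.

The second terms have total size $O(8^{-n})$. The third terms are $O(2^{-j})$ and their sum tends to $c_1$. The coefficient of the last term is $O(2^{-j})$ for $j\le n$ and $O(8^{-n})$ for $j>n$. For fixed $j$ it tends to
$$-H\,\frac B{A^2}\,\varsigma_j2^{-j}\sin(2^jB),$$
and these limits add up to $\kappa_1$. So, in the limit, the first $L$ steps leave $Y$ unchanged and replace $X$ by $X'=X^2+\kappa_1Y+c_1$. The next $L$ steps leave $X'$ unchanged and replace $Y$ by $Y^2+\kappa_2X'+c_2$. This is \eqref{eq:two}.
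\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
The function $\Psi$ attains its minimum exactly at the odd multiples of $\pi$. On $(3\pi,5\pi)$ the derivative of $\log(\Psi(B)-\Psi(\pi))$ is unbounded above near the left end and unbounded below near the right end. Hence there are $B_1<B_2$ in this interval with
$$\kappa_1(\pi,B_1)<\kappa<\kappa_1(\pi,B_2).$$
Choose $A_1<\pi<A_2$ very close to $\pi$ with $\Psi'(A_1)<0<\Psi'(A_2)$. On $[A_1,A_2]\times[B_1,B_2]$ the map $(\kappa_1,\kappa_2)$ is continuous and $H<0$. The function $\kappa_1-\kappa$ has strictly opposite signs on the sides $B=B_1,B_2$, and $\kappa_2$ has strictly opposite signs on the sides $A=A_1,A_2$. By the Poincar\'e--Miranda theorem, the image contains a neighborhood of $(\kappa,0)$. We conclude by Lemma \ref{lem:two}, since $\mathcal D$ is dense and $\RR(M)$ is closed.
\end{proof}

\section{Maps with an invariant line}\label{sec:line}
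For fixed $s,k,\eta$, let $K^{s,k,\eta}$ be the family, with parameters $(c,t)$, given by
$$y'=y^2+s(x+k)y+t,\qquad x'=x^2+c+\eta y'.$$
For $t=0$ the line $y=0$ is invariant. Let $\mathcal Q$ be the semigroup generated, under composition, by the real polynomials of one variable of degree one and two. We prove the following two statements by one construction.

\begin{prop}\label{prop:K}
$K^{s,k,\eta}\in\RR(M)$ for all $s\ne0$ and all $k,\eta$.
\end{prop}

\begin{prop}\label{prop:G}
Let $G\in\mathcal Q$ with $G(0)=0$. Then $\RR(M)$ contains the family
$$F^G_{\nu,\tau}(X,Y)=\big(X^2+\nu+Z,\;G(Z)\big),\qquad Z=XY+\tau.$$
\end{prop}

Let $r=r(\eta)=1+O(\eta)$ be the solution of $r(1+r\eta)=1$ near $1$.

\begin{lem}\label{lem:conj}
If $(k,\eta)$ is close to $(\sqrt2,0)$, then $K^{2r,k,\eta}\in\RR(M)$.
\end{lem}
\begin{proof}
In the coordinates $W=y/r+x+k$ and $V=rx$ the map becomes
$$W'=W^2-\frac{2k}rV+\Big(\frac t{r^2}+c+k-k^2\Big),\qquad V'=V^2+\eta r^3W'+r^2(c-\eta rk).$$
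This is \eqref{eq:two} with $(\kappa_1,\kappa_2)=(-2k/r,\eta r^3)$, after an affine change of parameters. Apply Proposition \ref{prop:two}.
\end{proof}

\subsection{The return map along a route}\label{sec:route}
Let $\omega_0=0$ and $\omega_{l+1}=-\sqrt{2+\omega_l}$. These points are distinct and converge exponentially to $-1$, from alternate sides. Fix $s>0$ and an odd $J$, and put
$$k_J=-\omega_J>1,\qquad\theta=s(k_J-1),\qquad\sigma=s(k_J+2),$$
$$C_J=\sum_{j\ge0}\ \prod_{l=1}^j\frac1{s(q^l(\omega_J)+k_J)}.$$
For $c=-2$, $k=k_J$ and $t=\eta=0$, the derivative $\partial y'/\partial y$ on the invariant line equals $\theta$ at $x=-1$, equals $\sigma$ at $x=2$, and vanishes at $x=\omega_J$. We assume that
\begin{equation}\label{eq:H}
\theta<1,\qquad\sigma>4,\qquad\frac{\log(\sigma/4)}{\log(\theta/2)}\notin\mathbb Q,\qquad C_J\ne0.
\end{equation}

A \emph{route} is an orbit $(z_i)_{i\in\mathbb Z}$ of $q$ with $z_i\to2$ as $i\to-\infty$ and $z_i=-1$ for large $i$. It avoids the points $\omega_l$, since these land on $2$. Given $a_0^*,b_0^*\ne0$, define
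$$a^*_{i+1}=2z_ia_i^*,\qquad b^*_{i+1}=s(z_i+k_J)b_i^*,\qquad e_i=\frac{(b_i^*)^2}{b^*_{i+1}},\qquad w_i=\frac{b_i^*}{a_i^*}.$$
The sequences $e_i$ and $w_i$ decay exponentially in both directions. We only use routes with $\sum w_i\ne0$, and choose $a_0^*$ so that $\sum w_i=1$.

An example is the \emph{simple route} $z_i=2\cos(2^{i+1}\pi/3)$. Its weights $w_i$ have one sign for $i\le0$, and $w_i=(-\theta/2)^iw_0$ for $i\ge0$. So their sum is not zero, and $\sum|w_i|\le3$ after normalization.

Fix a route and real numbers $Q\ne0$, $k'$, $\kappa$. Let $n\asymp m$ be large and $N=n+m+J+3$. Define an orbit $\hat x_{J+1},\dots,\hat x_{N+J}=0$ of $q$ backwards, by prescribing the signs of its points. In forward order these are a minus, then the signs of $z_{-n},\dots,z_m$, then $J$ minuses. Thus
$$\hat x_N=\omega_J,\qquad \hat x_{J+1}=-2+O(4^{-n}).$$
We say that the time $j=i+n+J+2$ \emph{corresponds} to $i\in[-n,m]$. At this time $\hat x_j=z_i+O(2^{i-m})$. Apart from $\hat x_{N+J}$ the points stay uniformly away from $0$, and apart from $\hat x_N$ they stay uniformly away from $\omega_J$.

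We close this orbit as in Lemma \ref{lem:two}. There is now one parameter, and its coefficient in the reduced equation tends to $2/3$. We get $\bar c=-2+O(4^{-n})$ and an orbit $\bar x_j=\hat x_j+O(4^{-n})$ of $x^2+\bar c$, of period $N$, with $\bar x_J=0$. Put $\bar k=-\bar x_0$. Define nonzero scales $a_j,b_j$, $0\le j\le N$, by
$$a_{J+1}=a_J^2,\qquad a_{j+1}=2\bar x_ja_j\ \ (j\ne J),\qquad a_N=a_0,$$
$$b_1=sa_0b_0,\qquad b_{j+1}=s(\bar x_j+\bar k)b_j\ \ (j\ne0).$$
The number $b_0$ will be chosen later, with $b_0=O(a_0)$.

The factors in these products differ from their values at $x=2$ or $x=-1$ by uniformly summable amounts, and they converge term by term. Hence there are constants $C',C''\ne0$ with
\begin{equation}\label{eq:asym}
a_0^{-1}\sim C'4^n(-2)^m,\qquad b_N/b_0\sim C''(\sigma/4)^n(-\theta/2)^m.
\end{equation}
For the same reason, if $j$ corresponds to $i$ and $j_0$ to $0$, then $a_j/a_{j_0}\to a_i^*/a_0^*$ and $b_j/b_{j_0}\to b_i^*/b_0^*$, and the two sides are comparable uniformly in $i$. By Kronecker's theorem we can let $n,m\to\infty$ so that $b_N/b_0\to Q$.

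Take
$$k=\bar k+a_0k',\qquad \eta=\kappa\Big/\sum_{j=1}^N\frac{b_j}{a_j},\qquad c=\bar c+\tfrac32a_{J+1}\nu,\qquad t=\frac{b_1\tau}{C_J},$$
where $(\nu,\tau)$ are the new parameters. Write an orbit of $K^{s,k,\eta}$ as $x_j=\bar x_j+a_jX_j$, $y_j=b_jY_j$. Then
\begin{align*}
Y_1&=(X_0+k')Y_0+\frac{b_0}{sa_0}Y_0^2+\frac t{b_1},\\
Y_{j+1}&=Y_j+\frac{b_j^2}{b_{j+1}}Y_j^2+\frac{a_jX_j+a_0k'}{\bar x_j+\bar k}Y_j+\frac t{b_{j+1}}\qquad(j\ge1),\\
X_{j+1}&=X_j+\frac{a_j}{2\bar x_j}X_j^2+\frac{c-\bar c}{a_{j+1}}+\eta\frac{b_{j+1}}{a_{j+1}}Y_{j+1},
\end{align*}
except that for $j=J$ the first two terms of the last line are replaced by $X_J^2$. The terms behave as follows.
\begin{itemize}
\item[-] By Lemma \ref{lem:cheb}, $a_j=O(a_0)$. So the terms with denominator $2\bar x_j$ or $\bar x_j+\bar k$ have total size $O(Na_0)\to0$.
\item[-] The sequence $(c-\bar c)/a_{j+1}$ converges in $\ell^1$ to a sequence supported on $j\ge J$, with sum $\frac32\nu\sum\varsigma_l4^{-l}=\nu$.
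\item[-] The sequence $t/b_{j+1}$ converges in $\ell^1$ to a sequence with sum $\tau$. Indeed, $|b_j|$ first grows and then decays geometrically, and the decaying part contributes $O(b_1/b_N)=O(a_0)$.
\item[-] Indexed by $i$, the sequence $\eta b_j/a_j$ converges in $\ell^1$ to $\kappa w_i$. The times $j\le J+1$ contribute $O((4/\sigma)^n)$.
\end{itemize}
At bounded times the coefficients $b_j^2/b_{j+1}$ tend to zero. Suppose that $b_0/(sa_0)\to\mu$. By Remark \ref{rem:err}, in the coordinates $x=\bar x_0+a_0X$, $y=b_0Y$, the $N$-th iterate acts as follows, up to errors tending to zero. First $(X,Y)$ is replaced by $(X^2+\nu,Z)$, where
\begin{equation}\label{eq:Z}
Z=(X+k')Y+\mu Y^2+\tau.
\end{equation}
Then, along the route,
\begin{equation}\label{eq:run}
Y_{j+1}=Y_j+\frac{b_j^2}{b_{j+1}}Y_j^2,\qquad\text{and $X$ gains }\ \kappa\sum_iw_iY_j .
\end{equation}
Finally $Y$ is multiplied by $Q$.

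\subsection{The simple route}
\begin{proof}[Proof of Proposition \ref{prop:K}]
Take $s=2$ and $J=1$, so that $k_J=\sqrt2$. Then
$$\theta/2=(1+\sqrt2)^{-1},\qquad \sigma/4=(1+\sqrt2)/\sqrt2.$$
Taking norms in $\mathbb Q(\sqrt2)$ shows that these numbers are multiplicatively independent. Also
$$C_1=1+\frac1{2\sqrt2}\Big(1+\frac1{2\sqrt2-4}\cdot\frac\sigma{\sigma-1}\Big)=1.$$
So \eqref{eq:H} holds. Use the simple route and $b_0=2a_0$, so that $\mu=1$. Since $2\theta>1$,
$$\sum_{j\ge1}\Big|\frac{b_j^2}{b_{j+1}}\Big|\asymp\max|b_j|\asymp a_0\theta^{-m}\asymp4^{-n}(2\theta)^{-m}\to0.$$
Hence $Y_j\to Z$ in \eqref{eq:run}, and the limit is $(X^2+\nu+\kappa Z,\,QZ)$.

We have $b_{J+2}/a_{J+2}\asymp1$, so $\eta=O((4/\sigma)^n)$. Replace the coefficient $s=2$ in the map by $2r(\eta)$, keeping the scales. This multiplies the terms linear in $Y_j$ by $1+O(\eta)$. Since $N\eta\to0$, the limit is unchanged. As $k\to\sqrt2$, Lemma \ref{lem:conj} and \eqref{eq:trans} show that the limit is in $\RR(M)$. In the coordinate $y=QY$ it reads
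$$y'=y^2+Q(X+k')y+Q^2\tau,\qquad X'=X^2+\nu+\kappa Q^{-2}y'.$$
The numbers $Q\ne0$, $k'$ and $\kappa$ were arbitrary.
\end{proof}

\subsection{Routes with prescribed nonlinearity}
Now let $s=2\pi$, and let $J$ be odd and large. Then $\sigma>18$, and $\theta\to0$ as $J\to\infty$. The $2$-cycle $(-1\pm\sqrt5)/2$ of $q$ has vertical multiplier
$$\sigma_2=s^2(k_J^2-k_J-1)<-1.$$
The number $k_J$ is algebraic and $s$ is transcendental. A multiplicative relation between $\sigma/4$ and $\theta/2$ would therefore force $\sigma/4=\theta/2$, and one between $|\sigma_2|$ and $\theta$ would force $|\sigma_2|=\theta^2$. Both are false. Moreover, $C_J$ is a rational function of $s$ with algebraic coefficients which equals $1$ at $s=\infty$. Hence $C_J\ne0$ and \eqref{eq:H} holds.

\begin{lem}\label{lem:route}
Let $\epsilon_1,\dots,\epsilon_h$ be nonzero reals and $\epsilon>0$. For all large odd $J$ there are a route, a number $b_0^*$ and indices $i_1<\dots<i_h$ such that
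$$|e_{i_l}-\epsilon_l|<\epsilon,\qquad\sum_{i\notin\{i_1,\dots,i_h\}}|e_i|<\epsilon,\qquad\sum_{i\ge i_1}|w_i|<\epsilon,\qquad\sum_i|w_i|\le4.$$
\end{lem}
\begin{proof}
Take the route with signs
$$(+)^\infty\,(-)^{m_1}(+-)^{n_1}\,(-)^{m_2}(+-)^{n_2}\cdots(-)^{m_h}(+-)^{n_h}\,(-)^\infty.$$
Let $i_0=0$ be the position of the first minus, and $i_l$ the last position of the block $(+-)^{n_l}$. Fix $J$ and $b_0^*$, and let all the lengths tend to infinity.

Near each junction of blocks, the route converges to one of three fixed orbits, with signs
$$(+)^\infty(-)^\infty,\qquad(-)^\infty(+-)^\infty,\qquad(+-)^\infty(-)^\infty.$$
Away from the junctions it is exponentially close to $2$, to $-1$, or to the $2$-cycle. None of these orbits contains $0$ or $\omega_J$. Hence $z_{i_l}\to-1$ and
$$b^*_{i_l}/b^*_{i_{l-1}}\sim\Gamma_l\,\theta^{m_l}\sigma_2^{n_l}$$
with constants $\Gamma_l\ne0$. By Kronecker's theorem we can choose the lengths so that $b^*_{i_l}\to\theta\epsilon_l$ for $1\le l\le h$. Then $e_{i_l}\to\epsilon_l$.

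The sequence $|b_i^*|$ decays geometrically on both sides of each $i_l$, so it suffices to estimate the limits of the other $e_i$ near these indices. For $l\ge1$ and $j\ge1$ we have $e_{i_l+j}\to\theta^j\epsilon_l$. Before it lands on $-1$, the third orbit stays away from $-1$, and backwards it converges exponentially to the $2$-cycle. So the terms $e_{i_l-j}$ contribute at most $C\theta|\epsilon_l|$ in the limit, with $C$ independent of large $J$. The terms near $i_0$ contribute $O(b_0^*/\theta)$. The second inequality follows by choosing first $J$ large, then $b_0^*$ small, and then the lengths large.

Finally, $b_i^*$ is bounded uniformly in the lengths, while $|a_i^*/a_0^*|\ge C^{-1}2^i$ for $i\ge0$ by Lemma \ref{lem:cheb}. So the weights converge in $\ell^1$ to those of the simple route. Since $i_1\to\infty$, the last two inequalities follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:G}]
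By inserting translations along the orbit of $0$, write $G$ as a composition of polynomials of degree at most two which fix $0$. After a small perturbation we can move all the linear factors to the left. So we may assume that
$$G=Q\,g_h\circ\dots\circ g_1,\qquad g_l(Y)=Y+\epsilon_lY^2,\qquad Q,\epsilon_l\ne0.$$
Use the route of Lemma \ref{lem:route}, with $k'=0$ and $\kappa=1$. Choose $b_0$ so that $b_{j_0}=b_0^*$. Then $b_j^2/b_{j+1}$, indexed by $i$, converges in $\ell^1$ to $e_i$, and $b_0\asymp b_N\asymp\theta^m$.

Put $\gamma=\log4/\log(\sigma/4)<0.93$. By \eqref{eq:asym} we have $4^n\asymp(2/\theta)^{\gamma m}$. Hence, for large $J$,
$$b_0/a_0\asymp\theta^m4^n2^m\asymp\big(2^{1+\gamma}\theta^{1-\gamma}\big)^m\to0.$$
So $\mu=0$ and $Z=XY+\tau$ in \eqref{eq:Z}.

Fix a bounded set of variables and parameters. In \eqref{eq:run}, $Y_j=Z+O(\epsilon)$ up to the time corresponding to $i_1$. At the end of the route, $Y_j=g_h\circ\dots\circ g_1(Z)+O(\epsilon)$. The variable $X$ gains $Z+O(\epsilon)$. The implied constants depend only on the bounded set and on the $\epsilon_l$. Thus $F^G$ is a limit of renormalizations of families $K^{2\pi,k,\eta}$, and Proposition \ref{prop:K} applies.
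\end{proof}

\section{Renormalizations of the Mira family}\label{sec:comp}
The aim of this section is the following.

\begin{theo}\label{th:A}
$\RR(M)=\SSS$.
\end{theo}

The elements of $\mathcal Q$ are far from arbitrary, since their Schwarzian derivative is never positive. We first show that they are nevertheless flexible on small, well separated intervals.

\subsection{Interpolation}
\begin{lem}\label{lem:steer}
Let $z_1,\dots,z_r$ be distinct reals, and let $v_1,\dots,v_r$ be distinct reals. There are $S_w\in\mathcal Q$ of fixed degree, depending smoothly on $w\in\R^r$ near $v$, with $S_w(z_j)=w_j$ and $S_w'(z_j)\ne0$.
\end{lem}
\begin{proof}
Let $P_c(x)=(x-c)^2$. Consider compositions $S=P_{c_m}\circ\dots\circ P_{c_1}$ for which the points $x_j=S(z_j)$ are distinct and $S'(z_j)\ne0$. Let $V\subset\R^r$ be the image of the differential of $(c_1,\dots,c_m)\mapsto(x_j)_j$.

Append two factors $P_{c''}\circ P_{c'}$. The conditions on $S$ exclude only finitely many values of $c'$, and then of $c''$. The new image, pulled back by the two factors, contains $V$ and the vector $(1/(x_j-c'))_j$. The functions $c'\mapsto1/(x_j-c')$ are linearly independent. So if $V\ne\R^r$, we can increase the rank.

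By induction we obtain a submersion onto an open set $O\subset\R^r$. After composing with an affine map we may assume that $O\subset(-2,2)^r$. Let $\ell$ be affine and invertible with $\ell(v_j)\in(-2,2)$. The preimages of $\ell(v_j)$ under $q^i$ are not critical, and they become dense in $[-2,2]$ as $i\to\infty$. Hence, for large $i$, there is $x\in O$ with $q^i(x_j)=\ell(v_j)$ for all $j$. Compose with $\ell^{-1}\circ q^i$ and take a local section of the submersion.
\end{proof}

\begin{lem}\label{lem:interp}
Let $z_j,v_j$ be as above, and let $g_1,\dots,g_r$ be real polynomials of degree at most two. There are $\delta_n\to0$ and $G_n\in\mathcal Q$ such that, locally uniformly on $\mathbb C$,
$$\frac{G_n(z_j+\delta_nx)-v_j}{\delta_n}\to g_j(x),\qquad 1\le j\le r.$$
\end{lem}
\begin{proof}
Fix $m=2^i>2r+1$, $E=q^i$ and $\delta_n=m^{-n}$. The points $o_j=2\cos(2\pi j/(m-1))$ are distinct fixed points of $E$ with multiplier $m$. Call a tuple $(g_j)$ \emph{realizable} from $z$ to $v$ if the conclusion holds with this sequence $\delta_n$. Realizable tuples can be composed, and they form a closed set by a diagonal argument.

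There is $P\in\mathcal Q$ with non-degenerate critical points $c_1,\dots,c_r$ whose values are distinct. Indeed, composing on the left with $(x-b)^2$, for a generic $b$ in the range, adds one such point.

Fix reals $t_j,t_j'$ and an integer $h\ge0$. By Lemma \ref{lem:steer}, choose $S_1,S_2,S_3\in\mathcal Q$ with
$$S_1(z_j)=c_j+\delta_nt_j,\qquad S_2(P(c_j))=o_j,\qquad S_3(o_j)=v_j+\delta_nt_j'.$$
Let $G_n=S_3\circ E^{n-h}\circ S_2\circ P\circ S_1$. The map $S_2\circ P\circ S_1$ sends $z_j+\delta_nx$ to a point at distance $O(\delta_n^2)$ from $o_j$. At this scale $E^{n-h}$ is asymptotically linear, with slope $m^{-h}/\delta_n$. So $G_n$ realizes
$$m^{-h}\lambda_j'(\lambda_jx+t_j)^2+t_j',$$
where $\lambda_j,\lambda_j'\ne0$ do not depend on $h,t,t'$.

Letting $h\to\infty$, with $t_j$ proportional to $m^h$ and suitable $t_j'$, we realize all affine tuples, between any two configurations. Taking $h=0$ and $t=t'=0$, we realize nonzero multiples of $x^2$. Composing these on both sides with affine tuples gives the lemma.
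\end{proof}

\subsection{The counter}
Let $(X_j)$, $j\in\mathbb Z/r$, be nonzero reals and $h_j$ real polynomials of degree at most two. Put
$$z_j=X_{j+1}-X_j^2-\tfrac32,\qquad\gamma_j=z_j/X_j,$$
and consider the families $T_j(u,v)=(u',v')$ given by
\begin{equation}\label{eq:T}
u'=2X_ju+v+p_1,\qquad v'=\gamma_{j+1}u'+h_j(v)+p_2.
\end{equation}

\begin{prop}\label{prop:counter}
$T_{r-1}\circ\dots\circ T_0\in\RR(M)$.
\end{prop}
\begin{proof}
Since $\RR(M)$ is closed, we may perturb the $X_j$. So we may assume that $0,z_0,\dots,z_{r-1}$ are distinct and that $0,\gamma_0,\dots,\gamma_{r-1}$ are distinct. Apply Lemma \ref{lem:interp} to send $z_j$ to $\gamma_{j+1}$ with the polynomial $h_j/X_{j+1}$, and $0$ to $0$ with the zero polynomial. Since $G_n(0)=o(\delta_n)$, we can subtract this constant and assume that $G_n(0)=0$.

Write $\delta=\delta_n$, and take $\nu=\frac32+\delta p_1$ and $\tau=\delta p_2$ in $F^{G_n}$. In the variables $X$ and $Z=XY+\tau$ this map is
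$$X'=X^2+\nu+Z,\qquad Z'=X'G_n(Z)+\tau.$$
It sends $(X_j+\delta u,\,z_j+\delta v)$ to $(X_{j+1}+\delta u',\,z_{j+1}+\delta v')+o(\delta)$, with $(u',v')$ as in \eqref{eq:T}. In the affine chart
$$X=X_0+\delta u,\qquad Y=\gamma_0+\delta\,(v-\gamma_0u-p_2)/X_0$$
we have $Z=z_0+\delta v+O(\delta^2)$. So the $r$-th iterate, in this chart, converges to $T_{r-1}\circ\dots\circ T_0$. Apply Proposition \ref{prop:G}.
\end{proof}

A \emph{word} is a composition as in Proposition \ref{prop:counter} with $X_0=X_1=1$. Since $T_j$ involves only $X_j,X_{j+1},X_{j+2}$, a composition of words is a word. Let $\mathcal W$ be the set of families $G$ for which there are words $W^\epsilon$, $\epsilon>0$, with $W^\epsilon_{\epsilon p}\to G_p$ as $\epsilon\to0$. This is a closed semigroup contained in $\RR(M)$. It contains the value at $p=0$ of every word, as a constant family.

\begin{lem}\label{lem:gen}
$\mathcal W$ contains the invertible affine maps, the fold $\Sigma$, and the translations by $p_1e$ and $p_2e$ for all $e\in\R^2$.
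\end{lem}
\begin{proof}
Consider a step with $X_j=X_{j+1}=X_{j+2}=X\in\{1,-2\}$, and put $\beta=2X$. For both values, $\gamma_{j+1}=1/\beta-\beta$. With $h_j(v)=-v/\beta$, the linear part of the step is
$$I_\beta=\begin{pmatrix}\beta&1\\1-\beta^2&-\beta\end{pmatrix},\qquad I_\beta^2=\id,\qquad\det I_\beta=-1.$$
The square of the step is the translation by
\begin{equation}\label{eq:transl}
\big((1+1/\beta)p_1+p_2\big)\,(1,\,1-\beta).
\end{equation}

First take $X=1$ and $p=0$. A general step is $C\circ(\id\times h)\circ U$, where $U(u,v)=(2u+v,v)$ and $C(u,v)=(u,v-\frac32u)$. Composing on the left with $I_2=I_2^{-1}$, we see that $\mathcal W$ contains $U^{-1}\circ(\id\times h)\circ U$ for every $h$ of degree at most two. It also contains the conjugates of these maps by $I_2$.

Linear $h$ give two one-parameter groups. In the coordinates $U$, their generators are
$$\begin{pmatrix}0&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\frac14\begin{pmatrix}3&1\\3&1\end{pmatrix}.$$
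Both off-diagonal entries of the second matrix are nonzero, so the two generate the Lie algebra $\mathfrak{gl}_2$. Together with $I_2$, the two groups therefore generate $GL_2(\R)$. The choices $h(v)=v+1$ and $h(v)=v^2$ now give all translations and the fold.

Next repeat the square of the step $\lfloor1/\epsilon\rfloor$ times, at the parameter $\epsilon p$. For $X=1$ the limit is the translation \eqref{eq:transl}. For $X=-2$ use a sequence $1,1,-2,\dots,-2$, with $h_j(v)=v$ in the boundedly many transition steps. These steps converge to invertible affine maps, which we can cancel in $\mathcal W$. So \eqref{eq:transl} is in $\mathcal W$ for $\beta=2$ and for $\beta=-4$. The forms $\frac32p_1+p_2$ and $\frac34p_1+p_2$ are independent. Conjugating by linear maps and composing finishes the proof.
\end{proof}

\begin{lem}\label{lem:lie}
$\SSS\subset\mathcal W$.
\end{lem}
\begin{proof}
Let $\mathfrak g$ be the set of smooth vector fields $V$ on $\R^2$, depending on $p$, such that for each sign there are $G^\epsilon\in\mathcal W$ with $(G^\epsilon-\id)/\epsilon\to\pm V$ as $\epsilon\downarrow0$. This is a closed vector space. If $V\in\mathfrak g$ is complete, its flow is in $\mathcal W$, by convergence of the Euler scheme. Conjugation by this flow preserves $\mathfrak g$, so $[V,\mathfrak g]\subset\mathfrak g$. Likewise $\mathfrak g$ is invariant under $GL_2(\R)$.

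By Lemma \ref{lem:gen}, $\mathfrak g$ contains the affine fields and the fields $p_ie$. It contains $v^2\partial_v$, because $(u,v+\epsilon v^2)$ is a composition of $\Sigma$ with affine maps. The linear images of $v^2\partial_v$ span the homogeneous quadratic fields. In particular the complete field $v^2\partial_u$ is in $\mathfrak g$.

Suppose that $\mathfrak g$ contains all fields of degree $n\ge2$ which are independent of $p$. Then it contains
$$[v^2\partial_u,v^n\partial_v]=-2v^{n+1}\partial_u,\qquad[v^2\partial_u,u^n\partial_u]=nu^{n-1}v^2\partial_u.$$
The forms of a given degree are an irreducible representation of $SL_2(\R)$. So the linear images of the first field span the divergence free homogeneous fields of degree $n+1$. The divergences of the linear images of the second span all forms of degree $n$. Hence $\mathfrak g$ contains all fields of degree $n+1$.

Since $[p_ie,V]=p_i\partial_eV$, a second induction shows that $\mathfrak g$ contains all fields which are polynomial in $(p,u,v)$. Being closed, it contains all smooth fields.

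It follows that $\mathcal W$ contains the time-one maps of all compactly supported time dependent fields. A family $G_p$ of diffeomorphisms is smoothly isotopic to a constant affine map: contract $p$ to $0$, and then deform $G_0$ to its affine part at the origin. Cutting off the generating field outside a large compact set shows that $G\in\mathcal W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
We have shown that $\SSS\subset\mathcal W\subset\RR(M)$. Conversely, $M_{a,c}$ is a composition of $\Sigma$ with invertible affine maps, so $\RR(M)\subset\SSS$.
\end{proof}

\section{Unfoldings of critical loops}\label{sec:loop}
\begin{defin}\label{def:loop}
Let $F$ be a family and $f=F_{t_0}$. We say that $f$ has a critical loop if, after replacing $F$ by an iterate,
\begin{itemize}
\item[$(L1)$] $f$ has a fixed point $S$ with non-real multipliers $\rho e^{\pm i\theta}$, $\rho>1$,
\item[$(L2)$] a point $z$ has a sequence of successive preimages which converges to $S$ and at which $Df$ is invertible,
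\item[$(L3)$] for some $k$, $f^k(z)=S$ and $f^k$ has a fold at $z$. That is, $Df^k(z)$ has rank one, and the second derivative along its kernel is not in its image.
\end{itemize}
The critical points of $F_t^k$ near $z$ form a curve $r\mapsto z(r,t)$. The family unfolds the loop if
$$(r,t)\mapsto\big(F_t^k(z(r,t))-S_t,\ \theta_t\big)\in\R^3$$
is a local diffeomorphism at the point corresponding to $(z,t_0)$.
\end{defin}

\begin{theo}\label{th:B}
Let $F$ be a real-analytic family which unfolds a critical loop at $t_0$. Every neighborhood of $t_0$ contains a non-empty open set $U$ such that $\SSS\subset\RR(F|V)$ for every non-empty open $V\subset U$. The map $F_t$ is universal for a residual set of $t\in U$.
\end{theo}

We show that loops produce the Mira family, and that the Mira family produces dense sets of loops.

\begin{prop}\label{prop:focus}
If a real-analytic family $F$ unfolds a critical loop at $t_0$, then $M\in\RR(F|V)$ for every neighborhood $V$ of $t_0$.
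\end{prop}
\begin{proof}
The multipliers of $S$ have equal modulus, so there are no resonances. By Poincar\'e's theorem there is a local coordinate $\zeta\in\mathbb C$, real-analytic in the point and in $t$, in which $F_t$ is multiplication by $\lambda=\rho e^{i\theta}$. By $(L2)$ we may assume that $z$ lies in this chart. Let $T$ denote $F_t^k$ near $z$, in the chart. The iterate $F_t^{n+k}$ is then $\lambda^nT$.

Let $\zeta$ be a critical point of $T$, and let $e\in\mathbb C$ be a unit vector in the kernel, chosen smoothly. Then
$$T(\zeta+xe+yie)=v+y\,\mathsf a+x^2\mathsf b+O(|xy|+y^2+|x|^3),$$
where $\mathsf c=\mathrm{Im}(\mathsf b\bar{\mathsf a})\ne0$ by $(L3)$. Since $F$ unfolds the loop, $(v,\theta)$ are coordinates on the space of pairs $(\zeta,t)$. Put $\Lambda=\rho^n|\mathsf a|$ and $\delta=\rho^{-2n}/\mathsf c$. For $(a,c)$ in a given disc, we solve
\begin{equation}\label{eq:tune}
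v=\lambda^{-n}\big(\zeta+c\,\delta\Lambda^{-1}ie\big),\qquad n\theta+\arg(\mathsf a/e)\equiv a/\Lambda\pmod{2\pi}.
\end{equation}
Write $\theta=\theta_{t_0}+\vartheta/n$ and reduce $n\theta_{t_0}$ modulo $2\pi$. In the variables $(nv,\vartheta)$, on a fixed bounded set, \eqref{eq:tune} is the fixed point equation of a contraction with constant $O(1/n)$. The solution satisfies $t=t_0+O(1/n)$. It depends smoothly on $(a,c)$, and its derivatives are exponentially small.

Put $x=\delta X$ and $y=\delta Y/\Lambda$. By \eqref{eq:tune},
$$\lambda^n\mathsf a=\Lambda e^{ia/\Lambda}\,e,$$
and the component of $\lambda^n\mathsf b$ along $ie$ is $\rho^n\mathsf c/|\mathsf a|+O(1)$. Substituting, we find that $\lambda^nT$ becomes
$$X'=Y+O(\rho^{-n}),\qquad Y'=X^2+aY+c+O(\rho^{-n}).$$
The Taylor remainder is a combination of $xy$, $y^2$ and $x^3$ with smooth coefficients, so the errors tend to zero with all derivatives in $(X,Y,a,c)$.

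Finally, replace the linearizing chart by its affine part at $\zeta$. In the variables $(X,Y)$ this is a change of coordinates which differs from the identity by $O(\delta^2\cdot\Lambda/\delta)=O(\rho^{-n})$. So the limit is unchanged.
\end{proof}

\begin{lem}\label{lem:piece}
Let $\psi_j:D_j\to\R^2$ be finitely many smooth embeddings of pairwise disjoint closed discs or rectangles. Some element of $\SSS_0$ coincides with $\psi_j$ on $D_j$ for every $j$.
\end{lem}
\begin{proof}
After a homothety, the images lie in $\R\times(-2,2)$. On this strip the map $\id\times q^i\in\SSS_0$ has $2^i$ inverse branches with disjoint images, half of which preserve orientation. For large $i$, lift the $\psi_j$ by distinct branches, so that all the lifts preserve orientation. The lifts have disjoint images, so they extend to a diffeomorphism of the plane by the disc theorem.
\end{proof}

Consider the disjoint sets
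$$B_\pm=\{|x\mp\tfrac12|\le\tfrac15,\ |y|\le1\},\qquad D=\{|x+iy|\le\tfrac1{10}\},\qquad R=[-2,2]\times[-5,-3].$$
There is a family $G\in\SSS$ such that, for $|p|\le1/10$,
$$G_p(x,y)=\begin{cases}\big(10(x\mp\frac12),\ \frac32y\mp\frac12\big)&\text{on }B_\pm,\\[2pt]
100\,e^{i(\pi/2+p_2)}(x+iy)&\text{on }D,\\[2pt]
\big(x,\ (y+4)^2+p_1\big)&\text{on }R.\end{cases}$$
To construct it, first rotate $D$ by the angle $p_2$, by a diffeomorphism which is the identity on the other sets. Then apply the fold $(x,(y+4)^2)$, which embeds $B_\pm$ and $D$ away from the image of $R$. Translate the image of $R$ by $(0,p_1)$, fixing the other images. Finish with a map from Lemma \ref{lem:piece}.

\begin{prop}\label{prop:blender}
Let $\tilde G$ be a family which is $\mathcal C^3$ close enough to $G$ on $\{|p|\le\frac1{10}\}\times(B_+\cup B_-\cup D\cup R)$. Then $\tilde G$ unfolds a critical loop at a dense set of parameters in $\{|p|<\frac1{10}\}$.
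\end{prop}
\begin{proof}
Let $\epsilon$ be the $\mathcal C^3$ distance. The map $\tilde G_p$ has a repelling focus $S_p=(x_S,y_S)$ in $D$. This point is $O(\epsilon)$-close to $0$, and its angle is $O(\epsilon)$-close to $\pi/2+p_2$, both in the $\mathcal C^1$ sense. The map expands $D$ diffeomorphically over $D\cup R$. So $(L1)$ holds, and every point of $R$ satisfies $(L2)$.

Fix a disc $V$ of parameters. Call a function $\gamma(x,p)$ on $[-1,1]\times V$ \emph{admissible} if
$$|\gamma|\le0.7,\qquad|\partial_x\gamma|\le0.01,\qquad m(\gamma):=\inf\big(\partial_{p_1}\gamma-|\partial_{p_2}\gamma|\big)\ge\tfrac12.$$
The critical values of the fold in $R$ contain the graph of an admissible function $\gamma_0$, which is $\mathcal C^1$ close to $p_1$.

For an admissible $\gamma$ put $\Delta(p)=\gamma(x_S,p)-y_S$. Suppose that $\Delta>0$ on $V$. Then $\gamma\ge-0.02$. The image of the part of the graph in $B_+$ contains the graph of a function $\gamma^+$ on $[-1,1]\times V$, with $|\gamma^+|\le0.6$ and $|\partial_x\gamma^+|\le0.01$. Differentiating the relation which defines $\gamma^+$ gives
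$$\partial_{p_i}\gamma^+=\big(\tfrac32+O(\epsilon)\big)\,\partial_{p_i}\gamma+O(\epsilon),$$
with the same factor for $i=1,2$. So $\gamma^+$ is admissible and $m(\gamma^+)\ge1.4\,m(\gamma)$. If $\Delta<0$ on $V$, the same holds with $B_-$.

Start from $\gamma_0$ and repeat this step as long as $\Delta$ has no zero in $V$. The functions stay bounded while $m(\gamma)$ grows exponentially, so the process stops. At a zero $p\in V$ of $\Delta$, a fold point in $R$ is mapped to $S_p$. All the iterates after the fold are local diffeomorphisms, so $(L3)$ holds.

The unfolding condition says that $d\Delta$ and $d\theta$ are independent. We have
$$d\Delta=(\partial_{p_1}\gamma,\partial_{p_2}\gamma)+O(\epsilon),\qquad d\theta=(0,1)+O(\epsilon),$$
and independence follows from $m(\gamma)\ge1/2$.
\end{proof}

\begin{rem}\label{rem:pi}
Suppose that a renormalization $A_p^{-1}\circ F^N_{\pi(p)}\circ A_p$ unfolds a critical loop at $p$. The condition in Definition \ref{def:loop} is invariant under parameter dependent conjugacy, and the map in it factors through $(r,\pi(p))$. Hence $D\pi(p)$ is invertible, and $F$ unfolds a critical loop at $\pi(p)$.
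\end{rem}

\begin{proof}[Proof of Theorem \ref{th:B}]
Restrict $F$ to the given neighborhood. By Proposition \ref{prop:focus}, Theorem \ref{th:A} and \eqref{eq:trans}, we have $G\in\SSS\subset\RR(F)$. So some renormalization of $F$ satisfies the hypothesis of Proposition \ref{prop:blender}. By Remark \ref{rem:pi}, its parameter change $\pi$ maps a small disc diffeomorphically onto an open set $U$, in which $F$ unfolds critical loops at a dense set of parameters. By Proposition \ref{prop:focus} and Theorem \ref{th:A} again, $\SSS\subset\RR(F|V)$ for every non-empty open $V\subset U$.

Let $\mathcal N$ be an open set of maps which meets $\SSS_0$. The set of $t\in U$ such that $F_t$ has a renormalization in $\mathcal N$ is open, and we have just shown that it is dense. The space of smooth maps has a countable base, so Baire's theorem applies.
\end{proof}

\section{The Mira family and other polynomial families}\label{sec:poly}
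\begin{proof}[Proof of Theorem C]
By Theorem \ref{th:A}, some renormalization $A_p^{-1}\circ M^N_{\pi(p)}\circ A_p$ is as close to $G$ as Proposition \ref{prop:blender} requires. By Remark \ref{rem:pi}, the Mira family unfolds a critical loop. Theorem \ref{th:B} gives the first statement.

The hypothesis of Proposition \ref{prop:blender} is open. So it still holds for $A_p^{-1}\circ(M_{\pi(p)}+P)^N\circ A_p$, for all $P$ in a small open ball $\mathcal B\subset\mathrm{Poly}_d$ around $0$. Consider the open set
$$\mathcal U=\{M_{\pi(p)}+P:\ |p|<\tfrac1{10},\ P\in\mathcal B\}\subset\mathrm{Poly}_d.$$
By Proposition \ref{prop:blender} and Remark \ref{rem:pi}, every non-empty open $V\subset\mathcal U$ contains a map at which one of the real-analytic families $(a,c)\mapsto M_{a,c}+P$ unfolds a critical loop. By Proposition \ref{prop:focus} and Theorem \ref{th:A}, the renormalizations of maps in $V$ accumulate at every element of $\SSS_0$. Baire's theorem concludes the proof as before.
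\end{proof}

\begin{proof}[Proof of Theorem D]
Fix $m\ge1$, and take disjoint translates $D_1,\dots,D_m$ of a disc containing $\Lambda$ in its interior. By Lemma \ref{lem:piece}, some element of $\SSS_0$ translates $D_j$ onto $D_{j+1}$ for $j<m$, and acts on $D_m$ as $g$, up to translations, taking the copy of $\Lambda$ back to $D_1$.

A universal map $f$ has a renormalization $A^{-1}\circ f^N\circ A$ arbitrarily close to this map. By the structural stability of hyperbolic attractors, $f^{Nm}$ has an attractor $\Lambda'$ on which it is conjugate to $g|\Lambda$. The sets $f^{Nj}(\Lambda')$, $0\le j<m$, are disjoint.

The map $f^{Nm}$ is an embedding near $\Lambda'$. So each $f^i(\Lambda')$ is a connected transitive attractor of $f^{Nm}$, with the same dynamics. Two transitive attractors of a map are equal or disjoint. Hence $\bigcup_if^i(\Lambda')$ is a transitive attractor of $f$, of the required type, with at least $m$ components. Since $m$ is arbitrary, there are infinitely many such attractors, and they are pairwise disjoint.
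\end{proof}

\end{document}
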